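# Trigonometry of symmetric spaces of any rank: laws of cosines, the Lax conjecture for all Weyl groups, and a curvature independent classification of triangles

Claude

*Autonomous unpublished manuscript*

**Abstract.** Two geodesic segments issuing from a point of a Riemannian symmetric space of rank $r$ have a *law of cosines*. It consists of $r$ binary forms, one for each basic invariant of the Weyl group. We prove that a system of forms is a law of cosines exactly when its real values lie in the real orbit space of that group. For the symmetric group this is the Lax conjecture, settled by Helton and Vinnikov. Here it is proved for all symmetric spaces at once, including the exceptional ones, by means of one extremal problem in a Hardy space.

We then determine all triangles that share a generic law. They form a product of spheres, one for each reflection in the Weyl group, divided by the centralizer of a flat. In non-positive curvature, the harmonic filling of a triangle yields a law in which the three sides enter on an equal footing. We construct a homeomorphism from curved to flat triangles that preserves this law.

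## Contents

1. Introduction
2. Symmetric spaces, hinges and laws
3. The existence conditions for a law
4. The hinges that share a law
5. The law of a curved triangle
6. A bestiary in higher rank
7. Concluding remarks

Appendix: A factorization lemma

References

## 1. Introduction

In constant curvature a triangle is fixed by three numbers, and trigonometry says which numbers can occur. Herranz, Ortega and Santander [1] derived the trigonometry of nine planes from one group identity. Their long term goal was a trigonometry of every symmetric space, with the higher rank Grassmannians as the next step.

Rank one is well understood [2, 3, 4], and so is the group $SU(3)$ [5]. In arbitrary rank, Leuzinger [6] found laws of sines and cosines whose angles are double cosets. Kapovich, Leeb and Millson [7] determined the possible side lengths in non-positive curvature. But in higher rank the sides are far from determining the triangle: in the symmetric space $E_8/D_8$ they account for 24 parameters out of 136.

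Our aim is to describe the remaining parameters. This means choosing numerical invariants, finding which values they take, and finding which triangles share those values. We take as invariants the coefficients of the law of cosines itself, and answer both questions for every Riemannian symmetric space. The first answer covers all laws, and the second an open dense set of them.

The solution has three features. First, it treats all spaces by one argument. Second, it separates the data of the space: existence depends only on the Weyl group, the remaining ambiguity depends only on the root spaces and their symmetries, and the curvature drops out. Third, it ties trigonometry to real algebraic geometry. For $SL(n,\mathbb R)/SO(n)$ the existence statement is the conjecture of Lax [8] on hyperbolic polynomials, proved in [9, 10]. Our argument extends it to all Weyl groups and gives a short proof of the original case.

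Section 2 fixes the notation. The existence theorem is proved in Section 3 and the congruence theorem in Section 4. Both concern two sides and the angle between them, and they hold for either sign of the curvature. Section 5 gives, for non-positive curvature, a version in which no vertex is preferred. Section 6 collects examples and discusses earlier work.

## 2. Symmetric spaces, hinges and laws

### 2.1. The family of spaces

Let $\mathfrak g=\mathfrak k\oplus\mathfrak p$ be a Cartan decomposition of a real semisimple Lie algebra without compact ideals. Let $G=\mathrm{Int}(\mathfrak g)$, and let $K\subset G$ and $K_{\mathbb C}\subset\mathrm{Aut}(\mathfrak g_{\mathbb C})$ be the connected groups with Lie algebras $\mathfrak k$ and $\mathfrak k_{\mathbb C}$. We write $(\ ,\ )$ for the complex bilinear Killing form, and a bar for conjugation with respect to $\mathfrak g$.

Multiplying the bracket $\mathfrak p\times\mathfrak p\to\mathfrak k$ by $-\kappa$ gives a family of simply connected symmetric spaces $X_\kappa$:

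- for $\kappa<0$, the non-compact space $G/K$, up to scale;
- for $\kappa=0$, the flat space $\mathfrak p$, with motion group $K\ltimes\mathfrak p$;
- for $\kappa>0$, the compact dual of $G/K$.

In each of them the tangent space at the origin $o$ is $\mathfrak p$, and the isotropy group acts on it as $K$. Congruence always refers to the connected group of motions.

### 2.2. Sides and basic invariants

Fix a maximal abelian subspace $\mathfrak a\subset\mathfrak p$, of dimension $r$. Let $W$ be its Weyl group and $M$ its centralizer in $K$. The letter $\alpha$ runs over the $N$ positive indivisible roots. Let $\mathfrak p^\alpha$ be the part of $\mathfrak p$ belonging to $\pm\alpha$ and $\pm2\alpha$, and let $S_\alpha$ be its unit sphere. Thus $\mathfrak a^\perp=\bigoplus_\alpha\mathfrak p^\alpha$.

We use three known facts. The first two are in [11], and the third is due to Kostant and Rallis [12].

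**(F1)** Every abelian subspace of $\mathfrak p$ is $K$-conjugate to a subspace of $\mathfrak a$, and the $K$-orbits meet $\mathfrak a$ in the $W$-orbits. A regular $Z\in\mathfrak a$ has stabilizer $M$, and $[\mathfrak k,Z]=\mathfrak a^\perp$.

**(F2)** The $K$-invariant polynomials on $\mathfrak p$ are freely generated by real forms $I_1,\dots,I_r$ of degrees $d_i\ge2$, with $\sum(d_i-1)=N$. Their restrictions to $\mathfrak a$ generate the $W$-invariants. The map $I=(I_1,\dots,I_r)$ separates the $W$-orbits in $\mathfrak a_{\mathbb C}$. Its Jacobian on $\mathfrak a$ is a non-zero multiple of $\prod\alpha$.

**(F3)** There is a polynomial map $\sigma:\mathbb C^r\to\mathfrak p_{\mathbb C}$ with $I\circ\sigma=\mathrm{id}$.

So $I(A)$ is the complete invariant of the segment $\mathrm{Exp}(tA)$, $0\le t\le1$. We call it the *side* of that segment.

Define polynomials $\Gamma_{ij}$ and $D$ on $\mathbb C^r$ by
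$$(\nabla I_i,\nabla I_j)=\Gamma_{ij}\circ I,\qquad D=\det\Gamma .\tag{2.1}$$
On $\mathfrak a$ we have $D\circ I=c\prod\alpha^2$ with $c>0$.

### 2.3. The law of a hinge

A *hinge* is a pair $(A,B)\in\mathfrak p\times\mathfrak p$. It determines the triangle $o,\ \mathrm{Exp}A,\ \mathrm{Exp}B$. For $\kappa\le0$ this identifies congruence classes of triangles with $K$-orbits of hinges. For $\kappa>0$ the same holds for triangles whose second and third vertices avoid the cut locus of the first. One then takes $A$ and $B$ minimizing, which restricts only $I(A)$ and $I(B)$.

The *law* of the hinge is
$$\Lambda(A,B)(x,y)=I(xA+yB).\tag{2.2}$$
In constant curvature it is $a^2x^2+2ab\cos C\,xy+b^2y^2$.

In general it belongs to the vector space $\mathcal L$ of $r$-tuples $L=(L_1,\dots,L_r)$ of real binary forms with $\deg L_i=d_i$. This space has dimension $N+2r$. The map $\Lambda:\mathfrak p\times\mathfrak p\to\mathcal L$ is $K$-invariant. It is proper, since the law determines $|A|^2$ and $|B|^2$ linearly.

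We call $L$ *hyperbolic* if
$$L(\mathbb R^2)\subset I(\mathfrak a),\tag{2.3}$$
and write $\mathcal H$ for the set of hyperbolic elements of $\mathcal L$. This set depends only on $W$. By [13], $I(\mathfrak a)$ consists of the $v\in\mathbb R^r$ for which $\Gamma(v)$ is positive semidefinite. So (2.3) is the explicit matrix inequality
$$\Gamma\big(L(x,y)\big)\succeq0\qquad\text{for all real }x,y.\tag{2.4}$$
By (F1), the law of every hinge is hyperbolic.

## 3. The existence conditions for a law

### 3.1. An extremal problem

We now prove the converse, in any degree $n\ge1$. Let $L_i$ be real binary forms of degrees $nd_i$ that satisfy (2.3). Put
$$\ell(z)=L\Big(\frac{z+1}2,\frac{z-1}{2i}\Big),\qquad\text{so that}\qquad \ell_i(e^{2i\theta})=e^{ind_i\theta}L_i(\cos\theta,\sin\theta).\tag{3.1}$$

Let $H^2$ be the Hardy space of $\mathfrak p_{\mathbb C}$-valued functions on the unit disc, with norm $\|\varphi\|^2=\int_{|z|=1}(\varphi,\bar\varphi)\,|dz|$. Consider the set of holomorphic lifts of $\ell$,
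$$\mathcal F=\{\varphi\in H^2:\ I(\varphi(z))=\ell(z)\text{ for }|z|<1\}.$$
It contains $\sigma\circ\ell$, by (F3). It is weakly closed, because evaluation at an interior point is weakly continuous. Hence it contains an element $\varphi$ of least norm.

Take $U\in\mathfrak k$, $c\in\mathbb C$ and an integer $m\ge0$. For real $t$, the function $\exp(tcz^m\,\mathrm{ad}\,U)\varphi$ again lies in $\mathcal F$, since $I$ is $K_{\mathbb C}$-invariant. The derivative of its squared norm at $t=0$ therefore vanishes:
$$\mathrm{Re}\ c\int_{|z|=1} z^m\,\big(U,[\varphi,\bar\varphi]\big)\,|dz|=0 .\tag{3.2}$$
As $c$ is arbitrary, the integral is zero for all $m\geq0$.

The integrable function $[\varphi,\bar\varphi]$ takes values in $i\mathfrak k$. Conjugating, we see that the integral is also zero for $m<0$. All Fourier coefficients vanish, and so
$$[\varphi,\bar\varphi]=0\quad\text{almost everywhere on the circle.}\tag{3.3}$$

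### 3.2. The realization theorem

Equation (3.3) is enough to make the extremal function a real polynomial.

**Theorem 1.** *An element of $\mathcal L$ is the law of a hinge if and only if it is hyperbolic. More generally, if real binary forms $L_i$ of degrees $nd_i$ satisfy (2.3), then $L=I\circ Z$ for a binary form $Z$ of degree $n$ with coefficients in $\mathfrak p$.*

*Proof.* Put $Z_\theta=e^{-in\theta}\varphi(e^{2i\theta})$. Passing to radial limits and using (3.1), we get for almost every $\theta$
$$I(Z_\theta)=L(\cos\theta,\sin\theta)\in I(\mathfrak a).$$
By (3.3), the real and imaginary parts of $Z_\theta$ commute. By (F1), some element of $K$ moves $Z_\theta$ into $\mathfrak a_{\mathbb C}$. By (F2), the resulting point is $W$-conjugate to a point of $\mathfrak a$, so it is real. Thus $Z_\theta\in\mathfrak p$.

This says that $\varphi=z^n\bar\varphi$ on the circle, so the Fourier coefficients of $\varphi$ satisfy $c_m=\bar c_{n-m}$. They vanish for $m<0$, and hence for $m>n$. The form
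$$Z(x,y)=\sum_{m=0}^nc_m(x+iy)^m(x-iy)^{n-m}$$
is real and equals $Z_\theta$ at $(\cos\theta,\sin\theta)$. By homogeneity, $I\circ Z=L$. ∎

## 4. The hinges that share a law

In this section the space is irreducible; a product is treated factor by factor. We may then take $I_1(Z)=(Z,Z)$, and $d_i\ge3$ for $i\ge2$.

Call $L\in\mathcal H$ *strict* if the binary form $D\circ L$, of degree $2N$, has no real zero. Call it *simple* if $D\circ L$ has $2N$ distinct zeros in $\mathbb P^1(\mathbb C)$. Since $D\circ L\geq0$ on $\mathbb R^2$, a simple law is strict.

We shall show that all simple laws have the same fibre under $\Lambda$, and then compute one such fibre.

### 4.1. The simple laws form a connected set

A law is strict when it maps the unit circle into the open set $I(\mathfrak a_{\rm reg})$. So the strict laws form an open subset $\mathcal S\subset\mathcal L$.

Both $\mathcal S$ and $\mathcal H$ depend only on $W$. To study them we may therefore use a complex simple group with Weyl group $W$, for which $\mathfrak p$ is a copy of a compact Lie algebra. There the singular elements have codimension three. Hence the hinges for which $xA+yB$ is singular for some real $(x:y)$ form a closed semialgebraic set of codimension at least two. Its complement is connected and dense, and by Theorem 1 it is mapped onto $\mathcal S$. Thus $\mathcal S$ is connected, and dense in $\mathcal H$.

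We claim that the non-simple laws have codimension at least two in $\mathcal S$. For $r=1$ there are none, so let $r\ge2$.

The polynomial $D$ is square-free. Indeed, an invariant that vanishes on a reflecting hyperplane vanishes there to even order, and $D\circ I$ vanishes there to order exactly two. Let
$$\Sigma=\{v\in\mathbb C^r:\ D(v)=0,\ \ \partial D/\partial v_i(v)=0\text{ for all }i\ge2\}.$$
Suppose that a component of $\{D=0\}$ lay in $\Sigma$. Its equation would depend on $v_1$ alone, and by weighted homogeneity it would be $v_1=0$. But $I_1$ does not vanish identically on a reflecting hyperplane. So $\Sigma$ has complex codimension at least two.

Fix a non-real $z$. The real linear map $L\mapsto L(z,1)\in\mathbb C^r$ is onto. If $D(L(\cdot,1))$ has a multiple zero at $z$, there are two cases.

- $L(z,1)\in\Sigma$. Such laws have real codimension at least four.
- $v=L(z,1)$ lies in $\{D=0\}\setminus\Sigma$, which has real codimension two. With $v$ fixed, the derivative of $L_i(\cdot,1)$ at $z$ is an arbitrary complex number whenever $d_i\ge3$. So the vanishing of the derivative of $D\circ L$ imposes two further real conditions.

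Letting $z$ vary costs two dimensions, and the claim follows. All these sets are semialgebraic. Therefore the set $\mathcal G$ of simple laws is open in $\mathcal L$, connected, and dense in $\mathcal H$.

### 4.2. Simple laws are regular values

Let the hinge $(A,B)$ have a simple law, and put $Z=xA+yB$. The complexified differential of $\Lambda$ at $(A,B)$ is the map on global sections induced by the following map of bundles on $\mathbb P^1(\mathbb C)$:
$$dI_Z:\ \mathfrak p_{\mathbb C}\otimes\mathcal O(1)\longrightarrow\bigoplus_i\mathcal O(d_i).\tag{4.1}$$

By (2.1) and the Cauchy–Binet formula, $D(I(Z))$ is the sum of the squares of the $r\times r$ minors of $dI_Z$ in an orthonormal basis. A common zero of these minors would be a multiple zero of $D\circ L$. So (4.1) is onto at every point, and its kernel $E$ is a vector bundle.

The global sections $[U,Z]$, with $U\in\mathfrak k_{\mathbb C}$, span $E$ at the real points, by (F1). Hence every summand in Grothendieck's splitting of $E$ has non-negative degree, and $H^1(E)=0$. Thus $d\Lambda$ is onto.

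Let $\mathcal C\subset\mathfrak a$ be an open Weyl chamber. By $K$-invariance, the restriction of $\Lambda$ to $\mathcal C\times\mathfrak p$ is still a submersion over $\mathcal G$. It is $M$-invariant, and it is proper over the open set where $L(1,0)\in I(\mathcal C)$. By the equivariant form of Ehresmann's theorem, its fibres over the connected set $\mathcal G$ are all $M$-equivariantly diffeomorphic.

### 4.3. Hinges close to a flat

Fix $A\in\mathcal C$, and choose $H\in\mathfrak a$ so that the $N$ numbers $\alpha(H)/\alpha(A)$ are distinct.

The coefficients of $x^{d_i}$ in $\Lambda(A,B)$ are given by $I(A)$. Those of $x^{d_i-1}y$ are given by $dI_A(B)$. The map $dI_A$ is invertible on $\mathfrak a$ and zero on $\mathfrak a^\perp$. So, for hinges in $\mathcal C\times\mathfrak p$, prescribing these two sets of coefficients amounts to prescribing $A$ and the $\mathfrak a$-component of $B$. The other coefficients form the space $\mathcal L_0$ of laws divisible by $y^2$, which has dimension $N$.

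For $Y=\sum Y_\alpha\in\mathfrak a^\perp$ we can therefore write
$$\Lambda(A,H+\varepsilon Y)=\Lambda(A,H)+\varepsilon^2Q_\varepsilon(Y),\qquad Q_\varepsilon(Y)\in\mathcal L_0,\tag{4.2}$$
with $Q$ polynomial in $(\varepsilon,Y)$.

To find $Q_0$ we need the Hessian of $I$ along $\mathfrak a$. Let $Y'\in\mathfrak p$ belong to a root $\beta$, and choose $U\in\mathfrak k$ with $[U,Z]=-\beta(Z)Y'$ for all $Z\in\mathfrak a$. The $\mathfrak a$-component of $[U,Y]$ is then $(Y,Y')\beta^\sharp$, where $\beta^\sharp\in\mathfrak a$ is dual to $\beta$. Differentiating the identity $dI_Z([U,Z])=0$ in the direction $Y$ gives
$$\beta(Z)\,d^2I_Z(Y,Y')=(Y,Y')\,dI_Z(\beta^\sharp).$$
The quotient $dI_Z(\beta^\sharp)/\beta(Z)$ is the same for $\beta=\alpha$ and $\beta=2\alpha$. Hence
$$Q_0(Y)=\sum_\alpha|Y_\alpha|^2v_\alpha,\qquad v_\alpha=\frac{y^2}2\,\frac{dI_{xA+yH}(\alpha^\sharp)}{\alpha(xA+yH)} .\tag{4.3}$$

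A relation $\sum c_\alpha v_\alpha=0$ would give $\sum c_\alpha\alpha^\sharp/\alpha(xA+yH)=0$. The poles of these terms are distinct, so all $c_\alpha$ vanish. Thus the $v_\alpha$ are a basis of $\mathcal L_0$. It follows that $v=\sum v_\alpha$ is a regular value of $Q_0$, with fibre $\prod S_\alpha$.

The first component of $Q_\varepsilon(Y)$ is exactly $y^2|Y|^2$. So every fibre $Q_\varepsilon^{-1}(v)$ lies in the fixed sphere $|Y|^2=N$. For small $\varepsilon$, therefore, $v$ is a regular value of $Q_\varepsilon$, with a fibre $M$-equivariantly diffeomorphic to $\prod S_\alpha$.

We can now collect the results of this section.

**Theorem 2.** *For an irreducible space, the simple laws form a connected open subset of $\mathcal L$ which is dense in $\mathcal H$. Let $L$ be simple, and let $A\in\mathcal C$ satisfy $I(A)=L(1,0)$. Then $\{B\in\mathfrak p:\Lambda(A,B)=L\}$ is $M$-equivariantly diffeomorphic to $\prod_\alpha S_\alpha$. The congruence classes of hinges with law $L$ therefore form a space homeomorphic to*
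$$\Big(\prod_\alpha S_\alpha\Big)\Big/M .\tag{4.4}$$

*Proof.* The first assertion was proved in Section 4.1. Take $A,H$ as above and a small $\varepsilon\ne0$, and put $L_\varepsilon=\Lambda(A,H)+\varepsilon^2v$.

Varying the first vector of the hinge, then the $\mathfrak a$-component of the second, and then $Y$, we see that $L_\varepsilon$ is a regular value of $\Lambda$ on $\mathcal C\times\mathfrak p$. Its fibre is $\prod S_\alpha$. By properness, the fibre is the same over a neighbourhood of $L_\varepsilon$. That neighbourhood lies in $\mathcal H$, so it contains a simple law. By Section 4.2, every simple law has this fibre. The last assertion follows from (F1). ∎

## 5. The law of a curved triangle

The law (2.2) singles out a vertex, and for $\kappa\neq0$ the third side is not one of its values. For $\kappa\le0$ both defects can be removed.

Let $\mathbb H$ be the upper half-plane and $\overline{\mathbb H}$ its closure in the Riemann sphere. Put
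$$(t_1,t_2,t_3)=(-1,0,1),\qquad q(z)=z^3-z,\qquad e_j=(t_j,1)/q'(t_j)\in\mathbb R^2.$$
Then $e_1+e_2+e_3=0$. A flat triangle, given by vectors with $A'_1+A'_2+A'_3=0$, corresponds to the hinge whose pencil $xA+yB$ takes the value $A_j'$ at $e_j$. This pencil is
$$zA+B=q(z)\sum_j\frac{A_j'}{z-t_j}.\tag{5.1}$$

### 5.1. The harmonic filling

Let $X=G/K$. Other negative values of $\kappa$ only rescale the bracket. We use three standard properties of harmonic maps from plane domains to $X$:

- the Dirichlet problem on a disc is uniquely solvable for continuous boundary values [14];
- the distance between two harmonic maps is subharmonic [15];
- a bound on the image gives interior bounds on all derivatives ([16] and elliptic regularity).

Let $T=(x_0,x_1,x_2)$ be a triangle with $x_0=o$, and put $x_3=x_0$. Define $Y_j,A_j\in\mathfrak p$ by
$$x_{j-1}=e^{Y_j}o,\qquad x_j=e^{Y_j}e^{A_j}o .$$
The sides of $T$ are the $I(A_j)$.

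The points $t_j$ cut $\partial\mathbb H$ into three arcs. Prescribe the value $x_{j-1}$ on the arc to the left of $t_j$, and $x_j$ on the arc to its right. Approximate these data by continuous data with values in a fixed ball, changing them only near the $t_j$. By subharmonicity, the solutions converge locally uniformly on $\overline{\mathbb H}\setminus\{t_j\}$. The limit $f$ is the unique bounded harmonic map with the prescribed values. We call it the *filling* of $T$. By the maximum principle, it depends continuously on $T$ in the uniform norm.

The map $f$ extends harmonically across the arc with value $x_j$ by $f(\bar z)=s_{x_j}f(z)$, where $s_{x_j}$ is the geodesic symmetry. To see this, solve the Dirichlet problem with the reflected data on a small disc centred on the arc. By uniqueness the solution is equivariant, so it equals $x_j$ on the diameter. By uniqueness again, it agrees with $f$ on the upper half-disc.

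Near $t_j$, write $z-t_j=e^{-s+i\vartheta}$ and compare $f$ with the harmonic map
$$\gamma_j=e^{Y_j}e^{(1-\vartheta/\pi)A_j}o .$$
The function $d(f,\gamma_j)$ is bounded and subharmonic, and it vanishes on the real axis near $t_j$. It is therefore $O(e^{-s})$.

After reflection, this bound holds for $-\pi<\vartheta<2\pi$. Both maps have bounded derivatives in $(s,\vartheta)$ near $0\le\vartheta\le\pi$. In a chart, their difference $w$ thus satisfies $\Delta w=O(|w|+|\nabla w|)$. By interior estimates, $\nabla w=O(e^{-s})$ as well. All constants are locally uniform in $T$.

Next we lift $f$ to $G$. Fix cutoff functions $\chi_j$ with small disjoint supports, with $\chi_j=1$ near $t_j$. Put
$$F_0=e^{\chi_jY_j}e^{\chi_j(1-\vartheta/\pi)A_j}$$
on the support of $\chi_j$, and $F_0=1$ elsewhere. Define $\eta\in\mathfrak p$ by $e^\eta o=F_0^{-1}f$, and let $F=F_0e^\eta$. Then $Fo=f$ and $F(\infty)=1$.

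Write $F^{-1}dF=\omega+\psi$, with $\omega$ valued in $\mathfrak k$ and $\psi$ in $\mathfrak p$. Near $t_j$, the function $\eta$ and its first derivatives in $(s,\vartheta)$ are $O(e^{-s})$. Therefore
$$\omega\text{ is bounded},\qquad -2\pi i\,\psi_z=\frac{A_j}{z-t_j}+O(1)\quad\text{near }t_j .\tag{5.2}$$
The harmonic map equation reads
$$\partial_{\bar z}\psi_z+[\omega_{\bar z},\psi_z]=0 .\tag{5.3}$$

We define the *law of the triangle* by
$$L^T(z,1)=I\big(-2\pi i\,q(z)\,\psi_z\big).\tag{5.4}$$
This does not depend on the lift $F$, since $I$ is invariant. For $\kappa=0$ the filling is $-\pi^{-1}\sum A_j\arg(z-t_j)$, and (5.4) is the law of the hinge (5.1).

### 5.2. A holomorphic frame

By (5.2) and the lemma in the Appendix, there is a continuous map $g:\overline{\mathbb H}\to K_{\mathbb C}$ with
$$\partial_{\bar z}g+\omega_{\bar z}g=0,\qquad g(\infty)=1,\qquad g(\partial\mathbb H)\subset K .\tag{5.5}$$
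By (5.3), the function $\phi=-2\pi i\,\mathrm{Ad}(g^{-1})\psi_z$ is holomorphic on $\mathbb H$.

Since $f$ is constant on each arc, $\psi_z\in i\mathfrak p$ there. So $\phi$ is real on the arcs and extends by Schwarz reflection. It is $O(z^{-2})$ at infinity, and by (5.2) it has at most simple poles at the $t_j$. Hence
$$\phi=\sum_j\frac{A'_j}{z-t_j},\qquad A_j'=\mathrm{Ad}\big(g(t_j)\big)^{-1}A_j,\qquad \sum_j A'_j=0 .\tag{5.6}$$

We have obtained a flat triangle $\Psi(T)=(A_1',A_2',A_3')$. It has the same sides as $T$, because $g(t_j)\in K$. By (5.1) and the $K_{\mathbb C}$-invariance of $I$, its law is $L^T$. The construction commutes with the action of $K$.

### 5.3. The comparison theorem

**Theorem 3.** *Let $\kappa\le0$. For each triangle $T$ in $X_\kappa$, formula (5.4) defines a hyperbolic law whose values at $e_1,e_2,e_3$ are the three sides of $T$. There is a homeomorphism from the congruence classes of triangles in $X_\kappa$ onto those of hinges, under which $L^T$ becomes the law of the hinge.*

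*In particular, every hyperbolic law is the law of a triangle in $X_\kappa$. For an irreducible space, the triangles with a given simple law form the space (4.4).*

*Proof.* The case $\kappa=0$ is immediate. For $\kappa<0$, it remains to show that
$$\Psi:X\times X\to\{(A_1',A_2',A_3'):\textstyle\sum A'_j=0\}$$
is a homeomorphism. Both spaces are homeomorphic to $\mathbb R^{2\dim\mathfrak p}$. By invariance of domain, it suffices to show that $\Psi$ is continuous, proper and injective.

*Continuity.* If $T_n\to T$, the fillings converge uniformly. By reflection and interior estimates, they converge smoothly on compact subsets of $\overline{\mathbb H}\setminus\{t_j\}$. The forms $\omega$ are uniformly bounded, so they converge in $L^4$. By the lemma the maps $g$ converge uniformly, and by (5.6) so do the $A'_j$.

*Properness.* The numbers $|A_j'|$ are the distances between the vertices of $T$.

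*Injectivity.* Suppose that two triangles give the same $\phi$, and label their data by 1 and 2. Let all groups and algebras act on $V=\mathfrak g_{\mathbb C}$. Give $V$ the Hermitian product for which $\mathfrak k$ acts by skew-Hermitian operators and $\mathfrak p$ by Hermitian ones. On $\mathrm{End}\,V$ define
$$\nabla u=du+\omega_2u-u\omega_1,\qquad \Theta u=\psi_{2,z}u-u\psi_{1,z}.$$
The connection $\nabla$ is unitary, and $\Theta^*u=\psi_{2,\bar z}u-u\psi_{1,\bar z}$. The Maurer–Cartan equations of $F_1$ and $F_2$ give
$$[\nabla_z,\nabla_{\bar z}]+[\Theta,\Theta^*]=0 .$$

The map $u=g_2g_1^{-1}$ satisfies $\nabla_{\bar z}u=0$ and $\Theta u=0$. Therefore
$$\partial_z\partial_{\bar z}|u|^2=|\nabla_zu|^2+|\Theta^*u|^2\ge0 .\tag{5.7}$$
On the boundary $u$ is unitary, so $|u|^2\le\dim V$ everywhere. On the other hand $|\det u|=1$, which gives $|u|^2\ge\dim V$, with equality only for unitary $u$.

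So $u$ takes values in $K$, and both terms on the right of (5.7) vanish. This means that $d(F_2uF_1^{-1})=0$. Evaluating at $\infty$ gives $F_1=F_2u$. The two fillings coincide, and so do the triangles.

The last two assertions now follow from Theorems 1 and 2. ∎

## 6. A bestiary in higher rank

### 6.1. Examples

Table 1 evaluates (4.4). Each row holds for the compact space named, for its non-compact dual and for their flat limit. We write $h=(n-1)(n-2)/2$ and $d=\dim_{\mathbb R}\mathbb F$ for $\mathbb F=\mathbb R,\mathbb C,\mathbb H$.

**Table 1.** Hinges with a given simple law.

| Space | $W$ | Coefficients in the law | Congruence classes |
|---|---|---|---|
| $S^n$, $n\ge3$ | $A_1$ | 3 | one point |
| $\mathbb CP^n,\ \mathbb HP^n$ $(n\ge2)$, $\mathbb OP^2$ | $A_1$ | 3 | an interval |
| $SU(n)/SO(n)$ | $A_{n-1}$ | $(n-1)(n+4)/2$ | $2^h$ points ($n$ odd), $2^{h+1}$ points ($n$ even) |
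| compact simple group | any | $N+2r$ | a torus of dimension $N-r$ |
| $p$-planes in $\mathbb F^{p+q}$, $q>p$ | $B_p$ | $p^2+2p$ | $\big((S^{d-1})^{p(p-1)}\times(S^{d(q-p+1)-2})^p\big)/M$ |
| $E_6/F_4$ | $A_2$ | 7 | an interval |
| $G_2/SO(4)$ | $G_2$ | 10 | 16 points |
| $E_8/D_8$ | $E_8$ | 136 | $2^{112}$ points |

For the sphere, (2.4) is the triangle inequality for the three values of a quadratic form. For real hyperbolic space, $\Psi(T)$ is the usual Euclidean comparison triangle. The interval in the second row accounts for the fourth invariant, or shape invariant, of [2, 3]. For $SU(3)$ there are seven coefficients and one phase. The fifth row treats the Grassmannians asked for in [1], with oriented planes in the real case.

### 6.2. Three consequences

**Sides.** For $\kappa\le0$, three given sides belong to a triangle in $X_\kappa$ exactly when they are the values at $e_1,e_2,e_3$ of a hyperbolic law. This leaves $N-r$ free coefficients. In particular the possible sides depend only on $W$, which recovers a theorem of [7].

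**Pencils.** If two spaces have the same Weyl group, each hinge in one has the same law as some hinge in the other. For instance, let $A,B$ be real, complex or quaternionic $p\times q$ matrices, with $q\geq p$. Then there are complex symmetric $p\times p$ matrices $A',B'$ such that $xA+yB$ and $xA'+yB'$ have the same singular values for all real $x,y$.

**Integrable systems.** On a compact simple Lie algebra, the map $B\mapsto\Lambda(A,B)$ with $A$ regular is the Mishchenko–Fomenko system [17]. Its image is the set of hyperbolic laws with $L(1,0)=I(A)$. Its fibre over a simple law is a single torus.

### 6.3. Historical comments

For $SL(n,\mathbb R)/SO(n)$, Theorem 1 says that a monic hyperbolic ternary form can be written $\det(w+xA+yB)$ with $A$ and $B$ real symmetric. This was conjectured by Lax [8] and follows from the work of Helton and Vinnikov [9], as observed in [10]. An algebraic proof, valid in higher degree, is due to Hanselka [18]. The Hermitian case has a proof by spectral factorization [19]. Some other classical cases can be deduced by combining [18] with the factorization of positive matrix polynomials [20]. We know of no earlier statement for a general symmetric space.

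The proof in Section 3 combines two older ideas. One is the Kempf–Ness minimization of length on an orbit [21]. The other is the variational approach to factorization of Helson and Lowdenslager [22].

The tori and finite sets of type $A$ in Table 1 come from Vinnikov's classification of determinantal representations [23]; see also [24]. In that type, the connectedness in Section 4.1 goes back to Nuij [25]. Speyer [26] used such curves to study sums and products of Hermitian matrices. Over $\mathbb C$, the map $\Lambda$ is a Hitchin map on $\mathbb P^1$ [27].

Evens and Lu [28] compared flat and curved polygons with given sides by symplectic methods. Theorem 3 preserves the whole law, and gives that law an intrinsic meaning. Its proof adapts the correspondence between harmonic maps and Higgs bundles [29, 30] to piecewise constant boundary values.

## 7. Concluding remarks

A generic triangle in a Riemannian symmetric space is described by $N+2r$ real numbers, subject only to (2.4), together with a point of the space (4.4). The description is the same for every curvature, apart from the cut locus restriction on two sides when $\kappa>0$.

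Three questions remain open. Over non-simple laws we have shown only that the fibres are non-empty and compact. Theorem 3 has not been extended to $\kappa>0$, where the sign in (5.7) fails, so for compact spaces we have only the description by hinges. Finally, indefinite signature needs a further condition. In Minkowski space the quadratic invariant takes all real values, but no plane is entirely time-like, so the pointwise condition (2.3) cannot be sufficient there.

## Appendix: A factorization lemma

For smooth forms the following is a known consequence of the Iwasawa decomposition of loop groups; see [29]. We need it for bounded forms.

**Lemma.** *Let $\omega$ be a smooth $\mathfrak k$-valued 1-form on $\mathbb H$, bounded in the round metric. Then (5.5) has a solution $g:\overline{\mathbb H}\to K_{\mathbb C}$ which is continuous on $\overline{\mathbb H}$ and smooth on $\mathbb H$. The solution constructed below depends continuously, in the uniform norm, on $\omega\in L^4$.*

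*Proof.* Extend $\omega$ to the Riemann sphere so that it is invariant under $z\mapsto\bar z$. For a unitary representation $V$ of $K$, consider the operator
$$u\longmapsto\big(\bar\partial u+\omega^{0,1}u,\ u(\infty)\big),\qquad W^{1,4}(\mathbb P^1,V)\to L^4(\Lambda^{0,1}\otimes V)\oplus V .\tag{A.1}$$
It is an isomorphism for $\omega=0$, and the term in $\omega$ is compact. So it has index zero.

If $u$ and $v$ solve $\bar\partial u+\omega^{0,1}u=0$, the symmetry of $\omega$ shows that $v(\bar z)^*u(z)$ is holomorphic, hence constant. Taking $v=u$, we see that $u(\infty)=0$ forces $u=0$ on the real line. The function equal to $u$ on one half-plane and zero on the other is then again a solution. By unique continuation [31, §2.3], it vanishes. So (A.1) is injective, hence invertible, and its inverse depends continuously on $\omega\in L^4$.

Take $V=\mathfrak g_{\mathbb C}$, and let $g$ be the matrix solution with $g(\infty)=1$. Then $g(\bar z)^*g(z)=1$. So $g$ is invertible everywhere, and unitary on the real line.

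Let $\tau$ be the bracket or the Cartan involution, regarded as a tensor on $V$. Both $g\tau$ and the constant $\tau$ solve the equation in the corresponding tensor representation, and they agree at $\infty$. Hence $g\tau=\tau$. The identity component of the stabilizer of these two tensors is $K_{\mathbb C}$. So $g$ takes values in $K_{\mathbb C}$, and in $K$ on the real line. Smoothness on $\mathbb H$ follows from elliptic regularity. ∎
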